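\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ddd}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
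\newcommand{\ch}{\mathbf{ch}}
\newcommand{\thin}{\mathrm{thin}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\Diff}{\mathrm{Diff}}

\title{A rigid secondary invariant of foliations\\ which takes every real value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth foliations of codimension four on a fixed closed manifold of dimension eleven on which the secondary characteristic class $\tilde c_3c_3$ takes every real value, although this class is invariant under deformations.

It follows that in every even codimension $q\ge 4$ there is a closed manifold with a continuum of deformation classes of foliations in a single homotopy class of plane fields. It also follows that Bunke's invariant $\rho$ takes uncountably many values in a range where it is rigid.

The foliations are obtained by summing infinitely many approximate cycles in groups of diffeomorphisms. We organize this summation using sheaf theory.
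\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we determine the set of values of a rigid secondary invariant of foliations. All foliations are real and of class $C^\infty$.

Let $\cF$ be a foliation of codimension $q$ on a manifold $M$. We choose a Bott connection $\nabla$ and a metric on its normal bundle $\nu$. With the normalization of \cite{Bu} we have the real forms
$$c_j:=i^{-j}\,\ch_{2j}(\nabla)\ ,\qquad \tilde c_j:=\tfrac12\, i^{-j}\,\widetilde{\ch}_{2j}(\nabla,\nabla^*)\quad (j \mbox{ odd})\ .$$
They satisfy $d\tilde c_j=c_j$, and a product $c_{j_1}\cdots c_{j_r}$ vanishes if $j_1+\dots+j_r>q$. For $q\le 5$ we therefore get a characteristic class
$$U(\cF):=[\tilde c_3c_3]\in H^{11}(M;\R)\ .$$
A smooth one-parameter family of foliations of codimension four is a foliation of codimension five on $[0,1]\times M$. Hence for $q=4$ the class $U$ is constant in such families. It is a rigid class in the sense of Heitsch \cite{He1}. Our main result is the following.

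\begin{theorem}\label{main}
There is a closed, connected, stably framed manifold $B$ of dimension $7$ with the following property. For every non-empty closed oriented $4$-manifold $F$ and every $t\in\R$ there is a foliation $\cF_t$ of codimension four on $B\times F$, transverse to the fibres $\{b\}\times F$, such that
$$\int_{B\times F}U(\cF_t)=t\ .$$
\end{theorem}

We call two foliations deformation equivalent if they are joined by a piecewise smooth path of foliations.

\begin{kor}\label{deform}
For every even $q\ge 4$ there is a closed manifold carrying a continuum of foliations of codimension $q$ which have homotopic tangent plane fields and are pairwise not deformation equivalent.
\end{kor}

In \cite{Bu} Bunke defines an invariant $\rho(M,\cF,V,s)\in\C/\Z$ of a closed odd-dimensional foliated spin manifold with a partially flat bundle $V$ and a stable framing $s$ of $\cF$. For $\dim M>2q+1$ it is rigid, by the same argument as above.

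\begin{kor}\label{rho}
For $M=B\times T^4$ and the stable framing $s$ induced from $B$ we have
$$\rho(M,\cF_t,\nu_\C\otimes\nu_\C,s)-\rho(M,\cF_t,\nu_\C\otimes\nu_\C^*,s)=[-2t]\in \C/\Z\ .$$
\end{kor}

\bigskip

The classical way to obtain a continuum of values of a secondary class is to deform a foliation. This is what Thurston \cite{Th1} did for the Godbillon-Vey class and Heitsch \cite{He2} for further variable classes. For rigid classes this is impossible, and the model case suggests that there are few values: the rigid Cheeger-Simons classes of flat bundles \cite{CS} take only countably many, because representation varieties have finitely many components. Hurder has constructed framed foliations with non-trivial rigid classes from normal Pontrjagin classes and used them to distinguish countably infinite families of foliations up to homotopy, see \cite{Hu2} and the survey \cite{Hu1}. Theorem \ref{main} shows that for foliations rigidity does not imply countability. Our foliation $\cF_t$ depends on $t$ through a sequence of binary digits.

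\bigskip

The idea of the proof is as follows. In codimension three the class $U$ gives an $8$-cocycle $c$ on $\Diff_c(\R^3)$ which is non-trivial on the Lie algebra. Modulo rapidly decreasing errors, sequences of small diffeomorphisms form a pro-nilpotent group. A Lie algebra cycle therefore yields approximate group cycles. Their boundaries are \emph{thin}, i.e., they are sums of differences of almost equal simplices. We use the fourth coordinate to convert thin chains into chains of rapidly decreasing diffeomorphisms of $\R^4$. Infinitely many of those can be placed side by side and thereby summed.

Infinite products of diffeomorphisms with disjoint supports go back to Mather \cite{Ma}, see also Tsuboi \cite{Ts}. The idea to express summability as the invertibility of $1-\mathrm{shift}$ is taken from the solid abelian groups of Clausen and Scholze \cite{ClS}. The overall strategy is modelled on the comparison of algebraic and topological $K$-theory by Corti\~nas and Thom \cite{CT}, where nilpotent quotients, excision \cite{SW} and infinite sums play similar roles.

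\bigskip

In Section \ref{basic} we introduce the sheaves which keep track of all estimates. Section \ref{groups} contains the constructions with diffeomorphisms, and in Section \ref{cocycles} we define the cocycles associated to $U$. The conversion of thin chains is carried out in Section \ref{thin}, and the approximate cycles are constructed in Section \ref{approx}. The proofs of the results stated above are finished in Section \ref{final}.

\section{Basic notions}\label{basic}

\subsection{Weighted sets and sheaves}

We introduce the site which indexes our families.

A \emph{weighted set} is a set $I$ with a function $N:I\to[1,\infty)$ such that all sets $\{N\le n\}$ are finite. A morphism is a map $f:I\to I'$ such that $(N'\circ f)/N$ and its inverse are bounded. ``Almost all'' means all but finitely many.

A family $v=(v_i)_{i\in I}$ in a Fr\'echet space $V$ has \emph{order} $a$ if $N^{a-\epsilon}v$ is bounded for every $\epsilon>0$. These families form a group $V^{(a)}(I)$. A family is \emph{rapid} if it has every order. We then write $v\in V^{(\infty)}(I)$, and we set $J:=\R^{(\infty)}$. Real families of order $0$ are called \emph{subpolynomial}. For a positive family $R$ we write $v\ll R$ if $R^{-r}v$ is bounded for all $r\ge 0$. If $v$ is rapid, then
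\begin{equation}\label{mild}
v\ll N^{-\omega(N)}\quad\mbox{for every function $\omega$ which tends to $\infty$ sufficiently slowly.}
\end{equation}
In particular $v\ll R$ for some rapid $R$.

Let $\bW$ be the category of weighted sets with $\#\{N\le n\}=n^{o(1)}$. The fibres of its morphisms have subpolynomial size. A \emph{sheaf} on $\bW$, or on a slice $\bW/I$, is a presheaf which sends finite disjoint unions to products. Exactness of a sequence of abelian sheaves is tested objectwise, and the free sheaves $\Z[I]$ are projective generators. The sections of a constant sheaf are the families with finitely many values. Tensor products and chain complexes of groups are always sheafified. We use homological grading.

\subsection{Local and summable sheaves}

We formalize the possibility of forming long sums and infinite sums.

For a subpolynomial family $L:I\to\nat$ we let $I[L]:=\{(i,n)\mid 0\le n\le L_i\}$, with weight $N_i$. We let $I^\sharp:=I\times\nat$, with weight $N_i+2^n$. On sections over these sets we have the shift $(Sx)_{i,n}:=x_{i,n+1}$, where $x_{i,L_i+1}:=0$.

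\begin{ddd}
An abelian sheaf $A$ is \emph{local} if $1-pS$ is bijective on $A(I[L])$ whenever $p\in\{1,2\}$ and $Lp^L$ is subpolynomial. It is \emph{summable} if in addition $1-2S$ is bijective on $A(I^\sharp)$ for all $I$.
\end{ddd}

Both classes are closed under sums, kernels, cokernels and extensions. The geometric series shows that $V^{(a)}$ is local and that $J$ is summable.

A complex is called local if its homology sheaves are local. The local complexes are the local objects of a Bousfield localization $\bL$ of the derived category, namely the one which inverts the maps $1-pS$ on the sheaves $\Z[I[L]]$. We call the maps inverted by $\bL$ \emph{local equivalences}. The same definitions apply on slices. There the generating maps are stable under tensoring with free sheaves, so local equivalences are stable under derived tensor products. A map which is a local equivalence on every slice is a local equivalence, since the internal derived Hom from its cone to a local complex vanishes.

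In the next two lemmas we work on a slice $\bW/I$. We set $M^{[L]}(K):=M(K[L])$.

\begin{lem}\label{power}
For every abelian sheaf $M$ the natural map $\Z[I[L]]\otimes M\to M^{[L]}$ is a local equivalence.
\end{lem}
\begin{proof}
The map sends $[n]\otimes m$ to the family with the single entry $m$ at position $n$. It is injective, since after a finite partition any two of finitely many given positions are either equal or everywhere different. Let $Z$ be the cokernel. We define $e:Z\to Z^{[L]}$ by letting $e_k$ delete the entries at positions $n<k$. Then $\ev_0\circ e=\id$. Furthermore $(1-S)e=0$, since its $k$-th component has a single entry.

Let $f:Z\to A$ be a derived map to a local complex. The functor $(-)^{[L]}$ is exact, and $f^{[L]}$ commutes with $S$ and $\ev_0$. Since $1-S$ is invertible on $A^{[L]}$, we get $f^{[L]}e=0$ and hence $f=\ev_0 f^{[L]}e=0$.
\end{proof}

Let $\Z^{\mathrm{sub}}$ be the sheaf of subpolynomial families of integers. Let $\D$ be the sheaf of subpolynomial families of dyadic rationals whose denominators are polynomially bounded in $N$.

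\begin{lem}\label{digits}
The inclusion $\Z\to\Z^{\mathrm{sub}}$ and the product $\D\otimes\D\to\D$ are local equivalences.
\end{lem}
\begin{proof}
Let $M[T]$ be the sheaf of Laurent polynomials $\sum_{n=-L'}^{L}a_nT^n$, where $2^{L'}$ is subpolynomial, $2^L$ is polynomially bounded, and the coefficients together form a section of $M$. Let $P$ be the union of the free sheaves on these ranges of exponents, and set $V:=\cone(1-2T:P\to P)$. By Lemma \ref{power} the map $V\otimes M\to\cone(1-2T:M[T]\to M[T])$ is a local equivalence.

For $M=\Z$ and for $M=\D$, evaluation at $T=1/2$ identifies the target with $\D$. Indeed, surjectivity follows from binary expansion. If $\sum a_n2^{-n}=0$, then $a=(1-2T)b$ with $b_n=-\sum_{m>n}2^{n-m}a_m=\sum_{m\le n}2^{n-m}a_m$, and $|b_n|\le\max|a_m|$. Thus $V\to\D$ and $V\otimes\D\to\D$ are local equivalences, which gives the second assertion.

In the same way $\Z^{\mathrm{sub}}$ is locally equivalent to the colimit, over all $L$ with $2^L$ subpolynomial, of the cones of $\Z[I[L]]\to\Z[I[L+1]]$, $[n]\mapsto[n+1]-2[n]$. After dividing by the copy of $\Z$ spanned by $[0]$ and reversing the numbering, this map becomes $1-2S$.
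\end{proof}

\subsection{Long chains}

We give an explicit model for the localization of a free sheaf.

\begin{ddd}
For a sheaf of sets $X$ we let $\cC(X)(I)$ be the Grothendieck group, with respect to disjoint union, of the pairs consisting of a morphism $K\to I$ in $\bW$ and a section of $X$ over $K$.
\end{ddd}

So a section of $\cC(X)$ is a family of formal sums of subpolynomial length. The sheaf $\cC(X)$ is local, again by the geometric series.

We will take for $X$ a sheaf of families of tuples of diffeomorphisms, possibly modulo the relation that the difference has order $b$, or is $\ll\delta$ for a given $\delta$. Such a sheaf has the following property.
\begin{itemize}
\item[$(*)$] If $f,g:K'\to K$ are morphisms over $I$ and $x\in X(K)$ satisfies $f^*x=g^*x$, then $x$ descends to the coequalizer of $f$ and $g$.
\end{itemize}
Indeed, the equivalence classes have subpolynomial size, and the estimates defining the relation survive sums of subpolynomial length.

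\begin{lem}\label{long}
If $X$ satisfies $(*)$, then $\Z[X]\to\cC(X)$ is a local equivalence.
\end{lem}
\begin{proof}
By $(*)$ the restriction of $X$ to $\bW/I$ is a filtered colimit of representable sheaves. Both functors preserve filtered colimits. After enumerating fibres and discarding the empty ones we can assume $X=I[L]$. Then $\cC(X)=(\Z^{\mathrm{sub}})^{[L]}$, and we apply Lemmas \ref{power} and \ref{digits}.
\end{proof}

In particular $\bL$ sends the projective generators to sheaves. Hence it preserves the connectivity of complexes. For a sheaf of groups $\Pi$ we write $C_*(\Pi):=\Z[\Pi^*]$ for the bar complex and $\cC_*(\Pi):=\cC(\Pi^*)$ for the complex of \emph{long chains}.

\subsection{Primitive classes}\label{prim}

We recall the properties of primitive homology classes which we need.

The rational homology of a group $\Pi$ is a connected cocommutative coalgebra. Let $P_*(\Pi)$ denote its primitive part. The functor $P_*$ preserves finite products and filtered colimits. If $\alpha,\beta:\Pi\to\Pi'$ have commuting images, then
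\begin{equation}\label{add}
(\alpha\cdot\beta)_*=\alpha_*+\beta_*\quad\mbox{on } P_*(\Pi)\ .
\end{equation}
The kernels of the iterated reduced coproducts form an exhaustive filtration $P_*=F_1\subseteq F_2\subseteq\dots$ of the reduced homology, and $F_n/F_{n-1}$ embeds naturally into the graded symmetric tensors in $P_*^{\otimes n}$. We write ${}^kg:=kgk^{-1}$.

\begin{lem}\label{train}
Let $\Pi\subseteq\Pi'$ be groups of families of diffeomorphisms, let $k$ be a family which normalizes $\Pi'$ and acts trivially on $P_*(\Pi')$, and let $M$ be a family of positive integers. Assume that the sets $k^m(\operatorname{supp}\Pi)$ for $0\le m\le M$ are disjoint, and that $\sigma(g):=\prod_{0\le m<M}{}^{k^m}g$ belongs to $\Pi'$ for all $g\in\Pi$. Then the inclusion and the conjugation by $k^M$ induce the same map $P_*(\Pi)\to P_*(\Pi')$.
\end{lem}
\begin{proof}
Apply \eqref{add} to the identity $\sigma(g)\cdot{}^{k^M}g=g\cdot{}^k\sigma(g)$.
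\end{proof}

\section{Groups of small diffeomorphisms}\label{groups}

\subsection{Three variables}

Let $O:=(0,1)^3$, and let $\Diff_0(O)$ be the identity component of $\Diff_c(O)$. This group is simple \cite{Th2}. Hence it is perfect and generated by time-one maps of vector fields. From now on the members of a family in $\Diff_0(O)$ are required to be supported in a common compact set.

We fix a non-decreasing unbounded function $\omega\ge 1$ with $\omega(2n)\le\omega(n)+1$ and set
$$\delta:=N^{-\omega(N)}\ .$$
The function $\omega$ will be chosen in Section \ref{final}. A morphism of weighted sets changes $\delta$ by a polynomially bounded factor, and $\log(1/\delta)=O(1+\log^2N)$.

\begin{ddd}
Let $\Gamma^+(I)$ be the group of families $g$ in $\Diff_0(O)$ such that $g-\id$ has some positive order. Let $\Gamma(I)$ be generated by $\Gamma^+(I)$ and the families with finitely many values. Let $E(I)$ be the normal subgroup defined by $g-\id\ll\delta$.
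\end{ddd}

\begin{lem}\label{perfect}
The group $E(I)$ is perfect. The group $\Gamma(I)$ is normally generated by the families $\exp(X)$, where $X$ is a family of vector fields with finitely many values.
\end{lem}
\begin{proof}
We can disregard finitely many indices. We use the smooth perfectness theorem \cite[Thm.~1]{HRT}: for a relatively compact open subset of $O$ there are compactly supported vector fields $X_1,\dots,X_r$ on $O$ such that every $g$ near $\id$ with support in this subset can be written as
$$g=[u_1,\exp X_1]\cdots[u_r,\exp X_r]\ ,$$
where $u_j\in\Diff_0(O)$ depends smoothly on $g$ and equals $\id$ for $g=\id$. If $g$ belongs to $\Gamma^+(I)$ or to $E(I)$, then so do the $u_j$. This proves the second assertion.

For the first it remains to see that $u\in E(I)$ and ${}^{\exp X}u$ agree in $H_1(E(I))$. We choose integers $M$ with $u-\id\ll 1/M\ll\delta$ and set $k:=\exp(X/M)\in E(I)$ and $w:=u\cdot{}^ku\cdots{}^{k^{M-1}}u$. As long as $\|v-\id\|_{C^r}\le1$ we have $\|v'v-\id\|_{C^r}\le\|v-\id\|_{C^r}+C_r\|v'-\id\|_{C^r}$. Therefore $w\in E(I)$. We conclude using $u\cdot{}^kw=w\cdot{}^{\exp X}u$.
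\end{proof}

\subsection{Four variables}

We add a coordinate $y$ in which there is room for many disjoint copies. In this and the next subsection $I$ can be any weighted set.

\begin{ddd}
Let $G(I)$ be the group of families $g$ of diffeomorphisms of $O\times\R$ such that $g-\id$ is rapid and $\operatorname{supp}g\subseteq C\times(-\ell,\ell)$ for a compact set $C$ and a rapid family $\ell$.
\end{ddd}

We write $T_t(x,y):=(x,y+t)$ and $D_\mu(x,y):=(x,\mu y)$.

\begin{lem}\label{conj}
The following families act trivially on $H_*(G(I);\Q)$:
\begin{enumerate}
\item families $f$ of orientation preserving diffeomorphisms of $O\times\R$ such that $f-\id$ is rapid in $C^\infty(O\times\R,\R^4)$,
\item the families $\exp(X)\times\id$, where $X$ has finitely many values.
\end{enumerate}
If $\mu^{\pm1}$ are positive and polynomially bounded, then $D_\mu$ acts trivially on $P_*(G(I))$.
\end{lem}
\begin{proof}
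By the disc theorem an orientation preserving diffeomorphism of $O\times\R$ agrees on any given compact set with a compactly supported one. So we can disregard finitely many indices. Every class is carried by a finitely generated subgroup $\Pi$, supported in some $C\times(-\ell,\ell)$. If the class is primitive, then we can assume that it is primitive in $\Pi$.

For 1.\ we choose a rapid $R$ with $\ell\ll R$ and $f-\id\ll R$. Cutting off $f-\id$ by a function $\chi(x,y/R)$ we get an element of $G(I)$ which induces the same conjugation on $\Pi$.

For 2.\ we apply Lemma \ref{train} with $M:=\lceil\ell^{-1/2}\rceil$ and $k:=T_{2\ell}\circ(\exp(X/M)\times\id)$. Since $M\ell$ is rapid, this and 1.\ show that $h:=\exp(X)\times\id$ fixes all primitive classes. Now let $x_1,\dots,x_n$ be primitive. The equalities ${}^hx_j=x_j$ hold in the subgroup of elements supported in $O\times(-\ell',\ell')$ for some rapid $\ell'$. We place $n$ translates of this subgroup side by side. The image of $x_1\times\dots\times x_n$ is then an $h$-invariant element of $F_n$ whose symbol is the symmetrization of $x_1\otimes\dots\otimes x_n$. Such elements span $F_n/F_{n-1}$, so $h$ acts trivially by induction on $n$.

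For the last assertion we can assume $\mu\le1/2$. By 1.\ we can translate $\Pi$ by $\ell^{1/3}$. Then Lemma \ref{train} applies with $M:=\lceil\ell^{-1/3}\rceil$ and $k:=D_{\mu^{1/M}}$.
\end{proof}

\subsection{Infinite sums}

\begin{prop}\label{summable}
For every $j$ the sheaf $A:=P_j(G)$ is summable.
\end{prop}
\begin{proof}
Note that $A$ is functorial for all maps under which the weights are polynomially comparable. We equip $I\times\nat$ with the weight $N_i+n$ and first show that $1-S$ is bijective on $A(I\times\nat)$.

The group $G(I\times\nat)$ is the directed union of the $S$-invariant subgroups $\Pi$ defined by $\operatorname{supp}g\subseteq C\times(-\ell,\ell)$ and $g-\id\ll\ell$, where $\ell$ is rapid and decreasing in $n$. Set $t_n:=\ell_n+2\sum_{m>n}\ell_m$ and
$$\sigma(g)_n:=\prod_{m\ge n}{}^{T_{t_m}}g_m\ .$$
The factors have disjoint supports and the product converges in every $C^r$-norm. We get a homomorphism $\sigma:\Pi\to G(I\times\nat)$ with $\sigma(g)={}^{T_t}g\cdot S\sigma(g)$. By \eqref{add} and Lemma \ref{conj} we have $(1-S)\sigma_*x=x$. So $1-S$ is surjective.

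Assume now that $x=Sx$. We can assume that this holds in $P_j(\Pi)$. Let $\varphi:\R\to(-2,2)$ be a diffeomorphism with $\varphi(u)=u$ on $[-1,1]$ and $\varphi(u)=\pm(2-1/\log|u|)$ near $\pm\infty$. The vector field $\varphi_*\partial_u$ extends smoothly by zero, and the derivatives of $\varphi^{-1}$ at $\varphi(u)$ grow polynomially in $u$. Choose a rapid family $R\ge\ell_0$ on $I$ with $\ell_0\ll R$. Let $h$ be the conjugate of $T_{2\ell_0}$ by $y\mapsto R\varphi(y/R)$, extended by the identity. Then $h-\id$ is rapid. The intervals $h^m(-\ell_0,\ell_0)$ are disjoint, and the derivatives of the maps $h^{\pm m}$ between the $0$-th and the $m$-th interval are polynomially bounded in $m$ and $1/R$. Hence $\sigma'(g):=\prod_{m\ge0}{}^{h^m}g_m$ defines a homomorphism $\Pi\to G(I)$. It satisfies $\sigma'(g)=g_0\cdot{}^h\sigma'(Sg)$, so $\sigma'_*x=x_0+\sigma'_*Sx$ and $x_0=0$. Applying this to the pull-back of $x$ along $((i,n),k)\mapsto(i,n+k)$ we get $x=0$.

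For a section $u$ indexed by $k\ge1$ we set $\Sigma u:=((1-S)^{-1}u)_1$. If $(1-S)W=u$, then $(1-S)(W_{2k})_k=(u_{2k}+u_{2k+1})_k$. Therefore $\Sigma u=u_1+\Sigma(u_{2k}+u_{2k+1})_k$. Consequently the operator on $A(I^\sharp)$ given by
$$(Yx)_{n}:=\Sigma\,(x_{n+\lfloor\log_2k\rfloor})_k$$
satisfies $Y=1+2YS$. It commutes with $S$ by naturality, so it is the inverse of $1-2S$.

Finally, $A(I[L])$ is the kernel of the surjective restriction from $I\times\nat$ (for $p=1$) or $I^\sharp$ (for $p=2$) to the subset $\{n>L\}$. This subset is a copy of the whole set with a polynomially comparable weight. Hence $1-pS$ is bijective on $A(I[L])$.
\end{proof}

\section{The period cocycles}\label{cocycles}

\subsection{Diffeomorphisms with ends}

We introduce groups which interpolate between almost equal diffeomorphisms of $O$.

Let $\Gamma_p\subseteq\Gamma^{p+1}$ be the sheaf of tuples whose entries are congruent modulo $E$. Then $\Gamma_\bullet$ is the \v{C}ech nerve of $\Gamma\to\Gamma/E$. A \emph{scale} is a positive family $\lambda$ such that $(\lambda/\delta)^{\pm1}$ are polynomially bounded. The scales form a sheaf.

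We consider families $g$ of diffeomorphisms of $O\times\R$, supported over a common compact subset of $O$, which have \emph{ends} $(g^-,g^+)\in\Gamma_1(I)$. By this we mean that $g=g^\pm\times\id$ for $\pm y\ge\ell$, for some family $\ell$.

\begin{ddd}
We let $g\in\cD_0(I)$ if $g-g^-\times\id\ll\delta$ and if one can take $\ell\ll\delta$. We let $g\in\cD_1(I)$ if for one, and hence every, scale $\lambda$ the family ${}^{D_\lambda}g-g^-\times\id$ is rapid and one can take $\lambda\ell$ rapid. We set $\cD_2:=\{(g,g')\in\cD_0^2\mid g^+=g'^-\}$.
\end{ddd}

Taking ends we get extensions
\begin{equation}\label{ext}
1\to G_1\to\cD_1\to\Gamma_1\to1\ ,\qquad 1\to G_0\times G_0\to\cD_2\to\Gamma_2\to1\ .
\end{equation}
To see the surjectivity let $u\in E(I)$, and choose $\ell$ with $u-\id\ll\ell\ll\delta$ and a smooth step function $\chi$. Then $(x,y)\mapsto(x+\chi(y/\ell)(u(x)-x),y)$ has the ends $(\id,u)$ and is a diffeomorphism for almost all indices. For the other indices we use an isotopy.

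The group $G_0(I)$ is $G(I)$ formed with the weight $1/\delta$, and conjugation by $D_\lambda$ identifies $G_1(I)$ with $G(I)$. Lemmas \ref{perfect} and \ref{conj} therefore have two consequences. In both extensions \eqref{ext} the quotient acts trivially on the rational homology of the kernel. Furthermore, the isomorphism $P_j(G_1)\cong P_j(G)$ is independent of $\lambda$, hence natural. So $P_j(G_1)$ is summable.

We now lift the face maps $d_j:\Gamma_2\to\Gamma_1$ to homomorphisms $d_j:\cD_2\to\cD_1$. Fix a diffeomorphism $\phi:\R\to(-1,1)$ which is the identity near $0$. We let $d_2(g,g')$ be the conjugate of $g$ by $\phi$, and $d_0(g,g')$ be the conjugate of $g'$ by $\phi+2$, both extended by their ends. We let $d_1(g,g')$ agree with $d_2(g,g')$ for $y\le1$ and with $d_0(g,g')$ for $y\ge1$.

\subsection{Linearization}

We construct a chain complex which computes primitive homology.

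Let $\Pi$ be one of the sheaves of groups $\Gamma_p,\cD_1,\cD_2,G_1,G_0,G_0^2$. We use the rational homogeneous bar complex with vertices $(g,\lambda)$, where $g\in\Pi$ and $\lambda$ is a scale, taken modulo the right action of $\Pi$ and modulo the subcomplex belonging to the trivial group. It computes the reduced rational homology of $\Pi$.

Let $e_1,e_2:O\to O$ be homotheties of ratio $1/3$ whose images have disjoint closures contained in $O$. On any compact set each $e_j$ agrees with an element of $\Diff_0(O)$. We define an endomorphism of the complex by
$$\psi(g,\lambda):=({}^{e_1}g\cdot{}^{e_2}g,\ \lambda/3)\ .$$

\begin{ddd}
We let $\cK\Pi$ be the localization of this complex of $\Q[\psi]$-modules at the prime ideal $(\psi-2)$. We use the same definition for $\Gamma/E$.
\end{ddd}

\begin{lem}\label{linear}
For the groups $\Pi$ listed above we have $H_*(\cK\Pi)=P_*(\Pi)$. The cross product of two classes of positive degree supported over $e_1O$ and $e_2O$ vanishes in $H_*(\cK\Pi)$. The functor $\cK$ sends the extensions \eqref{ext} to fibre sequences, and $\cK G_0\oplus\cK G_0\to\cK(G_0^2)$ is a quasi-isomorphism.
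\end{lem}
\begin{proof}
The group $\Diff_0(O)$ acts trivially on $H_*(\Pi(I);\Q)$, either by inner automorphisms or by Lemma \ref{conj}. By \eqref{add} the coalgebra map $\psi_*$ acts as $2$ on $P_*$. It therefore acts as $2^n$ on $F_n/F_{n-1}$. This gives the first assertion.

On a tensor product of two reduced homologies $\psi_*\otimes\psi_*$ is locally finite with eigenvalues $2^n$, $n\ge2$. Such a module is killed by the localization. The cross product in the second assertion intertwines $\psi_*\otimes\psi_*$ with $\psi_*$, because the cubes $e_1e_2O$ and $e_2e_1O$ can be exchanged within $\Diff_0(O)$ while the other two are kept fixed. This proves the second assertion. The remaining ones follow in the same way from the Hochschild-Serre spectral sequence and the K\"unneth formula.
\end{proof}

\subsection{Integration}

We represent the class $U$ by cochains, following Bott \cite{Bo}.

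Let $g_0,\dots,g_k$ be diffeomorphisms of $\R^n$ with $n\in\{3,4\}$, let $m_0,\dots,m_k$ be constant metrics, and let $\nabla$ be the standard connection. On $\Delta^k\times\R^n$ we equip the bundle $T\R^n$ with the Bott connection $\sum t_jg_j^*\nabla$ and the metric $\sum t_jg_j^*m_j$. Defining the transgression by linear interpolation we get a closed form $\Omega:=\tilde c_3c_3$. It is compatible with faces and with right translations.

For $n=3$ we use $m_j=dx^2$. For $n=4$ and a vertex $(g_j,\lambda_j)$ we use $m_j=dx^2+\lambda_j^2dy^2$. We define cochains on $\Gamma$ and on $\cD_1$ by
$$c:=\int_{\Delta^8\times\R^3}\Omega\ ,\qquad b:=\int_{\Delta^7\times\R^4}\Omega\ .$$
Wherever all $g_j$ have the form $g'_j\times\id$, the form $\Omega$ is pulled back from $\Delta^k\times\R^3$. In particular the integrand of $b$ vanishes there. We record the following properties.
\begin{enumerate}
\item By Stokes' theorem $c$ is a cocycle, and $b\circ\partial=\pm(c^+-c^-)$, where $c^\pm$ denotes the evaluation of $c$ on the ends.
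\item We have $b\circ(d_0-d_1+d_2)=0$ on the chains of $\cD_2$.
\item We have $c\circ\psi=2c$ and $b\circ\psi=2b$, since $\Omega$ does not change if all metrics are multiplied by the same constant. So both cochains extend to the complexes $\cK$.
\item The values of $b$ are rapid. Indeed, after conjugation by $D_\lambda$ the diffeomorphisms differ from products by rapid families, and the metrics and their inverses are polynomially bounded. Similarly, the values of $c$ on two simplices which are congruent modulo $E$ differ by a rapid family.
\end{enumerate}
In particular we get a chain map $b:\cK G_1\to J[7]$.

\section{Factorization on thin chains}\label{thin}

In this section we show that on thin chains the cocycle $c$ factors over $b$ in the range of degrees which matters to us.

Let $\cC^\thin$ be the kernel of $\cC_*(\Gamma^+)\to\cC_*(\Gamma^+/E)$. Its sections are the long sums of differences of congruent simplices. By summation we have a chain map $c:\cC^\thin\to J[8]$. We define
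$$\cB:=\tau_{\le8}\,\cone\big(b:\cK G_1[1]\to J[8]\big)\ .$$
The homology sheaves of $\cB$ are summable, and we have an exact sequence
\begin{equation}\label{coker}
P_7(G_1)\stackrel{b}{\longrightarrow}J\longrightarrow H_8(\cB)\ .
\end{equation}

\begin{prop}\label{descent}
The composition $\cC^\thin\stackrel{c}{\to}J[8]\to\cB$ vanishes in the derived category.
\end{prop}
\begin{proof}
Since $\cB$ is local, by Lemma \ref{long} it suffices to prove this for the kernel of $C_*(\Gamma^+)\to C_*(\Gamma^+/E)$. In the derived category this kernel maps to $\cK^\thin:=\ker(\cK\Gamma\to\cK(\Gamma/E))$, compatibly with $c$. So we consider $c:\cK^\thin\to J[8]$.

\medskip

\emph{The first two \v{C}ech degrees.} Using the maps $d_0-d_1+d_2$ we define
$$Y:=\cone(\cK\Gamma_2\to\cK\Gamma_1)\ ,\quad Y':=\cone(\cK\cD_2\to\cK\cD_1)\ ,\quad Y'':=\cone(\cK(G_0^2)\to\cK G_1)\ .$$
By Lemma \ref{linear} we have a fibre sequence $Y''\to Y'\to Y$. The map $d_0-d_1$ induces $Y\to\cK^\thin$. By the properties 1., 2.\ and 4.\ above, $\pm b$ is a null homotopy of the pull-back of $c$ to $Y'$. Therefore $c|_Y$ is, up to sign, the composition
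$$Y\to Y''[1]\stackrel{b}{\to}J[8]\ .$$
The map $d_0-d_1+d_2$ vanishes identically on both summands of $\cK G_0\oplus\cK G_0$. Hence $Y''\simeq\cK G_1\oplus(\cK G_0\oplus\cK G_0)[1]$, and $b$ vanishes on the second summand. It follows that $c|_Y$ factors over $b:\cK G_1[1]\to J[8]$. So the map $Y\to\cB$ is zero.

\medskip

\emph{The higher \v{C}ech degrees.} The \v{C}ech nerve $\Gamma_\bullet$ resolves $\Gamma/E$. Thus $\cK^\thin$ is quasi-isomorphic to the total complex of
$$\dots\to M_3\to M_2\to M_1\ ,\qquad M_p:=\bigcap_{j\ge1}\ker(d_j)\subseteq\cK\Gamma_p\ ,$$
in which $M_p$ is shifted by $p-1$. The map from the subcomplex $\cone(M_2\to M_1)$ to $\cK^\thin$ factors over $Y$. Hence $\cK^\thin\to\cB$ factors over the quotient $Z$ by this subcomplex.

We write $\Gamma_p=E^p\rtimes\Gamma$ using the $0$-th entry. Then $M_p$ is the direct summand of $\cK\Gamma_p$ annihilated by the $p$ commuting idempotents which kill one factor $E$ each. Before localization, the corresponding summand of the Hochschild-Serre spectral sequence starts with $H_*(\Gamma;\tilde H_*(E;\Q)^{\otimes p})$. Since $E$ is perfect, the homology of $M_p$ vanishes below degree $2p$, and $H_{2p}(M_p)$ is generated by cross products $u_1\times\dots\times u_p$ with $u_j\in H_2(E;\Q)$. Consequently $H_j(Z)=0$ for $j<8$, and $H_8(Z)$ is a quotient of $H_6(M_3)$. As $\cB$ is $8$-truncated, a map $Z\to\cB$ is determined by its effect on $H_8$. It remains to show that every map from $H_6(M_3)$ to a local sheaf is zero.

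\medskip

\emph{The last obstruction.} Let $u_1,u_2,u_3\in H_2(E(I);\Q)$. These classes are primitive, and we choose a finitely generated subgroup in which they are so. We then choose a subpolynomial family $L$ such that $\epsilon:=3^{-L}$ satisfies $g-\id\ll\epsilon\ll\delta$ for its generators $g$. Conjugating all three classes by $e_2^n$ for $0\le n\le L$ and taking cross products we obtain a section $x\in H_6(M_3)(I[L])$ with $x_0=u_1\times u_2\times u_3$.

Since $e_2$ acts trivially on the homology of $\Gamma_3$, the section $(1-S)x$ vanishes on $\{n<L\}$. For $n=L$ the three classes are supported in a cube of side $\epsilon$ in $e_2O$. We apply Lemma \ref{train} in $E(I)$ to the first of them, taking for $k$ a translation of length about $\sqrt\epsilon$, cut off near the boundary of $O$. It shows that this class can also be represented with support in $e_1O$. By Lemma \ref{linear} we get $x_L=0$. Thus $(1-S)x=0$, and every map to a local sheaf kills $x$, and therefore $x_0$.
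\end{proof}

\begin{rem}
The degree $8$ is the largest one for which this argument works. In higher degrees one would have to lift $\Gamma_3$ as well, and the gluing $\cD_2\to\cD_1$ is not associative in a sense compatible with our estimates. This is the reason why we treat the class $\tilde c_3c_3$ and not all rigid classes.
\end{rem}

\section{Approximate cycles}\label{approx}

\subsection{A Lie algebra cycle}

Let $C\subset O$ be a closed cube, and let $\fh$ be the Lie algebra of vector fields supported in $C$. As a Fr\'echet space $\fh$ is isomorphic to the space of rapidly decreasing sequences. To see this, identify the interior of $C$ with $\R^3$ by the tangent function and expand in Hermite functions. We write $\hat\Lambda^*\fh$ for the completed Chevalley-Eilenberg chain complex in positive degrees.

Let $\fa_3$ be the Lie algebra of formal vector fields on $\R^3$. By the theorem of Gelfand and Fuks its reduced homology is finite-dimensional and vanishes below degree $7$, and $\tilde c_3c_3$ defines a non-zero class in $H^{11}(\fa_3)$, a member of the Vey basis \cite[\S2.2]{Fu}. The derivative of the smooth cocycle $c$ is a continuous cocycle $\gamma$ on $\fh$. It represents the integral of this class over $\R^3$, see \cite{Bo}.

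\begin{lem}\label{xi}
There is a cycle $\xi\in\hat\Lambda^8\fh$ with $\gamma(\xi)=1$.
\end{lem}
\begin{proof}
We use the diagonal filtration \cite{Gu}, \cite[\S2.4]{Fu} in its homological form. A chain of degree $m$ is an antisymmetric smooth section over $C^m$ which is flat at the boundary. Let $\Phi_j$ be the subcomplex of sections which are flat along the locus of tuples with fewer than $j$ different points. Then $\Phi_1=\hat\Lambda^*\fh$, and the filtration is finite in each degree.

By Whitney's extension theorem $\Phi_j/\Phi_{j+1}$ consists of the jets along the locus of tuples with at most $j$ different points which are flat along the smaller locus and at the boundary. Its Spencer resolution is the $\Sigma_j$-invariant part of the complex of forms on $C^j$, flat along the diagonals and the boundary, with values in $(\hat\Lambda^*\fa_3)^{\hat\otimes j}$. Here the form degree is counted negatively. We filter by the form degree. The coefficient complex is continuously homotopy equivalent to its homology, which lies in degrees $\ge7j$ and on which the translations act trivially.

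It follows that $\Phi_j/\Phi_{j+1}$ is acyclic below degree $7j-3j$, so $H_7(\Phi_2)=0$. It also follows that $H_8(\Phi_1/\Phi_2)\cong H^3_c(\R^3)\otimes H_{11}(\fa_3)$, where $\gamma$ corresponds to the integral times $\tilde c_3c_3$. The map $H_8(\Phi_1)\to H_8(\Phi_1/\Phi_2)$ is surjective, and this proves the lemma.
\end{proof}

\subsection{Comparison with the Lie algebra}

We calculate the homology of long chains modulo rapid errors.

For $0<a\le\infty$ let $\Gamma^{(a)}\subseteq\Gamma^+$ be defined by $g-\id\in\fh^{(a)}$. We fix $a<\infty$ and set, for $a\le\beta\le\infty$,
$$Q^\beta:=\Gamma^{(a)}/\Gamma^{(\beta)}\ ,\qquad\Lambda^\beta_m:=\operatorname{im}\big((\hat\Lambda^m\fh)^{(ma)}\to(\hat\Lambda^m\fh)^{(0)}/(\hat\Lambda^m\fh)^{(\beta)}\big)\ .$$
Then $\Lambda^\beta_*$ is a local complex. In this subsection we omit the degree zero terms of all bar complexes.

Let $\beta<\infty$. The Lie algebra $\fn^\beta:=\fh^{(a)}/\fh^{(\beta)}$ is nilpotent. The time-one map satisfies $\exp X=\id+X+O(X^2)$. By successive approximation it induces a bijection $\fn^\beta\to Q^\beta$, and by Taylor expansion the group law corresponds to the Campbell-Hausdorff series.

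For a nilpotent Lie algebra $\fn$ over $\Q$, integration of the Maurer-Cartan form over straight simplices defines a natural chain map $\cI:C_*(\exp\fn)\to\Lambda^*_\Q\fn$ given by universal polynomials. It is a quasi-isomorphism. This follows from Nomizu's theorem \cite{No} by passing to the colimit over finitely generated subgroups, compare \cite[\S5]{SW}. Composing with $\Lambda^*_\Q\fn^\beta\to\Lambda^\beta_*$ and extending by summation we get
$$\cI:\cC_*(Q^\beta)\to\Lambda^\beta_*\ .$$

\begin{prop}\label{nil}
The complexes $\cC_*(Q^\infty)$ and $\Lambda^\infty_*$ are the limits of the corresponding complexes for finite $\beta$, and the resulting map $\cI:\cC_*(Q^\infty)\to\Lambda^\infty_*$ is a quasi-isomorphism.
\end{prop}
\begin{proof}
We work on $\bW/I$. Call a long chain $\beta$-thin if it vanishes in $\cC_*(Q^\beta)$, i.e., if it is a long sum of differences of simplices which agree to order $\beta$. Consider long chains $z^\beta$, $\beta\in\nat$, such that $z^{\beta+1}-z^\beta$ is $\beta$-thin. We set $z_i:=z_i^{\beta(i)}$, where $\beta(i)\to\infty$. The conditions that $z$ is a long chain of $\Gamma^{(a)}$ and that $z-z^\beta$ is $\beta$-thin for every $\beta$ amount to countably many estimates, one for each seminorm, exponent and $\beta$. They hold if $\beta(i)$ grows sufficiently slowly. The same diagonal argument shows that a chain which is $\beta$-thin for all finite $\beta$ is $\infty$-thin, and it also applies to $\Lambda^\beta_*$. This proves the first assertion.

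The transition maps of both towers are surjective. By the Milnor sequence it suffices to show that $\cI$ induces a pro-isomorphism on the homology in each degree. By Lemma \ref{long} we have $\cC_*(Q^\beta)\simeq\bL(\Lambda^*_\Q\fn^\beta)$. The functor $\bL$ preserves connectivity, and exterior powers are retracts of tensor powers. So it suffices to show for every $m$ that
\begin{equation}\label{tensor}
\bL\big((\fn^\beta)^{\otimes m}\big)\to(\fh^{\hat\otimes m})^{(ma)}/(\fh^{\hat\otimes m})^{(\beta)}\ ,\qquad\beta\ge ma\ ,
\end{equation}
is a pro-isomorphism on homology.

We identify $\fh^{\hat\otimes m}$ with the rapidly decreasing functions on $\nat^m$. Let $D_m^{\alpha}\subseteq(\fh^{\hat\otimes m})^{(\alpha)}$ be the subsheaf of families which are supported in a box of subpolynomial size and whose entries are dyadic rationals with polynomially bounded denominators. It is local. Truncation and rounding show that the target of \eqref{tensor} equals $D_m^{ma}/D_m^\beta$, and in particular that $\fn^\beta=D_1^a/D_1^\beta$.

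On a box of subpolynomial size all the standard norms are equivalent up to subpolynomial factors. After multiplication by a power of two, $D^\alpha_m$ is therefore the union over these boxes of the sheaves of box-indexed sections of $\D$. Lemmas \ref{power} and \ref{digits} imply that
$$D_1^{\alpha_1}\otimes\dots\otimes D_1^{\alpha_m}\to D_m^{\alpha_1+\dots+\alpha_m}$$
is a local equivalence. All these sheaves, as well as $\fn^\beta$, are torsion free. Hence the source of \eqref{tensor} is the total cofibre of the $m$-cube with vertices $D_m^{ja+(m-j)\beta}$. The target is the total cofibre of the cube in which all vertices except the final one are replaced by $D_m^\beta$. The cokernels $D_m^\beta/D_m^{ja+(m-j)\beta}$ for $j<m$ form pro-zero towers in $\beta$. This finishes the proof.
\end{proof}

\begin{lem}\label{period}
If $z\in\cC_8(\Gamma^{(a)})(I)$ is a cycle in $\cC_*(Q^\infty)$, then $c(z)=\gamma(\cI z)$ modulo rapid families.
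\end{lem}
\begin{proof}
The formal power series on $\fh^k$ with continuous homogeneous terms form a cochain complex for the Campbell-Hausdorff product. Differentiation is a quasi-isomorphism from this complex to the continuous Chevalley-Eilenberg complex, with right inverse $\cI^*$. This is the formal van Est theorem, which reduces to the abelian case by filtering by the degree. Hence the Taylor series of $c$ has the form $\gamma\circ\cI+f\circ\partial$. Truncating it in degree $\beta/a$ we see that $c(z)-\gamma(\cI z)$ has order $\beta$, for every finite $\beta$.
\end{proof}

\section{Proofs of the main results}\label{final}

\subsection{Small cycles with prescribed periods}

We combine Sections \ref{thin} and \ref{approx}. On a cycle of $\Diff_c(\R^4)$ the cochain $b$ computes the integral of $U$ over the associated flat $\R^4$-bundle \cite{Bo}. This number is independent of the metrics and invariant under conjugation by orientation preserving embeddings. In particular we have a map $b:P_7(G)\to J$, compatible with the isomorphism $P_7(G_1)\cong P_7(G)$.

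\begin{theorem}\label{onto}
For every $I\in\bW$ the map $b:P_7(G(I))\to J(I)$ is surjective.
\end{theorem}
\begin{proof}
Let $r\in J(I)$. The family $\alpha_{i,n}:=2^{-n}r_i$ on $I^\sharp$ has order $1$ and satisfies $\alpha=2S\alpha$. We apply Proposition \ref{nil} with $a=1/8$. It provides a chain $z\in\cC_8(\Gamma^{(a)})(I^\sharp)$ whose boundary is $\infty$-thin and which satisfies $\cI[z]=[\alpha\xi]$. The restriction of $\alpha$ to $n=0$ is rapid, so we can take $z=0$ there. By the injectivity in Proposition \ref{nil} we have
$$z-2Sz=e+\partial w$$
for a long chain $w$ and an $\infty$-thin chain $e$. By Lemma \ref{period} the family $\eta:=c(z)-\alpha$ is rapid. It satisfies $c(e)=\eta-2S\eta$.

So far $\delta$ has not been used. By \eqref{mild} we can now choose $\omega$ such that $\partial z$ and $e$ are sections of $\cC^\thin$. The pair $(\partial z,\eta)$ then defines a class
$$y\in H_8\big(\cone(c:\cC^\thin\to J[8])\big)(I^\sharp)\ ,$$
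and $y-2Sy=[(\partial e,c(e))]=0$. By Proposition \ref{descent} the map $J[8]\to\cB$ extends over this cone. Since $H_8(\cB)$ is summable, the image of $y$ in $H_8(\cB)(I^\sharp)$ vanishes. The restriction of $y$ to $n=0$ is $[(0,-r)]$. Hence $r$ maps to zero in $H_8(\cB)(I)$, and the assertion follows from \eqref{coker}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We apply Theorem \ref{onto} to $I=\nat$ with the weight $N_m=2^{\sqrt m}$ and to the rapid family $r_m=2^{-m}$. Framed bordism and homology agree rationally. So there are a closed connected stably framed $7$-manifold $B$, an integer $d\ge1$, and a homomorphism
$$(\varrho_m)_{m\in\nat}:\pi_1(B)\to G(I)$$
such that the flat bundle associated to $\varrho_m$ has the period $d\,2^{-m}$.

The widths of the supports of the $\varrho_m$ in the $y$-direction are summable. After translations we can assume that these supports lie in disjoint slabs of a bounded box. Since $\varrho_m\to\id$ rapidly, for every subset $A\subseteq\nat$ we get a homomorphism
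$$\varrho_A:=\prod_{m\in A}\varrho_m:\pi_1(B)\to\Diff_c(\R^4)\ .$$
The integrand of $b$ is local, so the period of $\varrho_A$ is $d\sum_{m\in A}2^{-m}$. For any given $m_0$, the subsets $A\subseteq\{m\ge m_0\}$ yield all numbers in $[0,d\,2^{1-m_0}]$. The product of several homothetic copies of $\varrho_A$ with disjoint supports has the corresponding multiple as its period, and conjugation by a reflection changes the sign. In this way every $t\in\R$ is the period of a homomorphism $\varrho$.

It remains to trivialize the bundles. Choose $\chi\in C_c^\infty(\tilde B)$ with $\chi\ge0$ and $\sum_g\chi(gp)=1$, and set $\Psi_p:=\sum_g\chi(gp)\varrho(g)$. Then $\Psi_{gp}\circ\varrho(g)=\Psi_p$. For $p$ in a compact fundamental domain only finitely many $g\in\pi_1(B)$ contribute. If $m_0$ is large, then for these $g$ the derivative of $\varrho(g)$ is uniformly close to the identity, independently of $t$. So all $\Psi_p$ are diffeomorphisms. They identify the flat bundle with $B\times\R^4$, and the foliation becomes horizontal outside a compact set. We embed $\R^4$ into $F$ and extend by the horizontal foliation. \qed

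\subsection{Proof of Corollary \ref{deform}}

For $q=4$ we use the foliations $\cF_t$. Their tangent plane fields are homotopic since they are all transverse to the fibres.

Let $q=4+2k$. The class $\tilde c_3c_3c_2^k$ is defined in codimension $q+1$, so it is rigid in codimension $q$. The classifying space of framed Haefliger structures of codimension two is $3$-connected \cite{Th2}. Therefore $\C P^2$ has a Haefliger structure whose normal bundle is the Hopf bundle. Its class $c_2$ is a non-zero multiple of $p_1\ne0$.

We form the product of $\cF_t$ on $M:=B\times T^4$ with $k$ copies of this structure. The forms $\tilde c_3$ and $c_3$ are additive and vanish on $\C P^2$, and $c_3c_2$ vanishes on $M$. Hence the integral of $\tilde c_3c_3c_2^k$ over $M\times(\C P^2)^k$ is a fixed non-zero multiple of $t$. The normal bundle does not depend on $t$, and it embeds into the tangent bundle after we multiply by a torus of large dimension.

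By Thurston's theorem \cite{Th3}, a Haefliger structure of codimension $\ge2$ together with an embedding of its normal bundle into the tangent bundle is homotopic to a foliation. The resulting foliations have homotopic plane fields and different rigid classes. \qed

\subsection{Proof of Corollary \ref{rho}}

We identify $\nu^*$ with $\nu$ using the metric. By the definition of $\rho$ and the transgression formula for differential $K$-theory classes in \cite{Bu}, the difference in question is represented by
$$\int_M\hat{\mathbf A}(\nabla)\wedge\ch(\nabla)\wedge\widetilde{\ch}(\nabla,\nabla^*)\ ,\qquad\widetilde{\ch}(\nabla,\nabla^*)=\sum_{j\ \mathrm{odd}}2i^j\tilde c_j\ .$$
The coefficient of $\tilde c_1$ in degree $11$ vanishes because $q=4$. The remaining terms are $-2\tilde c_3c_3$ and multiples of $\tilde c_3c_2c_1$ and $\tilde c_5c_1$. Since $c_1=d\tilde c_1$, the last two are cohomologous to $c_3c_2\tilde c_1=0$ and $c_5\tilde c_1=0$. \qed

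\end{document}
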